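# Hyperpolar actions on symmetric spaces of noncompact type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify hyperpolar actions of every cohomogeneity on every symmetric space of noncompact type, reducible or not. Each has the same orbits as the canonical extension of a product of Hermann actions, cohomogeneity one actions and a group of translations. We also reduce orbit equivalence of these actions to orbit equivalence on boundary components.

## 1. Introduction

Let $M=G/K$ be a symmetric space of noncompact type, with $G=I^0(M)$ and $K=G_o$. A closed connected subgroup $H\subset G$ acts *hyperpolarly* if some complete connected flat submanifold, called a *section*, meets all orbits, and always orthogonally. Every cohomogeneity one action is hyperpolar.

### Previous results

Berndt and Tamaru [BT13] proved that a cohomogeneity one action on an irreducible $M$ is one of the foliations of [BT03], or has a totally geodesic singular orbit, or comes from one of two constructions: the canonical extension and the nilpotent construction. Díaz-Ramos, Domínguez-Vázquez and Otero [DDO] treated reducible spaces. Sanmartín-López and Solonenko [SS] determined all nilpotent constructions and so completed the classification in cohomogeneity one. Otero, Solonenko and Tamaru [OST] then reduced the cohomogeneity one problem on spaces of mixed type to spaces of a single type.

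In higher cohomogeneity, an indecomposable hyperpolar action on a space of *compact* type is orbit equivalent to a Hermann action, by Kollross [K02, K17]. For noncompact type, two classes have been classified:

- hyperpolar actions without singular orbits, by Berndt, Díaz-Ramos and Tamaru [BDT];
- hyperpolar actions of reductive algebraic subgroups on irreducible spaces, by Kollross [K11]; see also Koike [Ko].

To my knowledge the general case, with singular orbits and nonreductive groups, has remained open. See [DL] for a recent account of the field. We settle the general case here.

### Notation

Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition, $\theta$ its involution and $\kappa$ the Killing form. Orthogonality and $\ominus$ refer to $\langle X,Y\rangle=-\kappa(X,\theta Y)$. Fix a maximal abelian $\mathfrak a\subset\mathfrak p$, with restricted roots $\Sigma$, root spaces $\mathfrak g_\beta$ and simple roots $\Lambda$.

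A subset $\Phi\subset\Lambda$ defines a parabolic subalgebra
$$\mathfrak q_\Phi=\mathfrak l_\Phi\oplus\mathfrak n_\Phi,\qquad \mathfrak l_\Phi=\mathfrak c_\Phi\oplus\mathfrak s_\Phi\oplus\mathfrak a_\Phi .$$
Here $\mathfrak a_\Phi=\bigcap_{\alpha\in\Phi}\ker\alpha$. The semisimple ideal $\mathfrak s_\Phi$ of $\mathfrak l_\Phi$ is generated by the $\mathfrak g_{\pm\alpha}$ with $\alpha\in\Phi$, and $\mathfrak c_\Phi\subset\mathfrak k$ is the remaining ideal. The simple ideals of $\mathfrak s_\Phi$ correspond to the connected components of $\Phi$. We write $S_\Phi$, $N_\Phi$, and so on for the corresponding connected subgroups. The *boundary component* $B_\Phi=S_\Phi\cdot o$ is a symmetric space of noncompact type with tangent space $\mathfrak b_\Phi=\mathfrak s_\Phi\cap\mathfrak p$.

Let $\Gamma\subset\Lambda$ be connected and $\alpha\in\Gamma$. The coefficient of $\alpha$ defines a grading $\mathfrak s_\Gamma=\bigoplus_j\mathfrak s^j$. For a subspace $\mathfrak v\subset\mathfrak s^1$ invariant under $\mathfrak s^0\cap\mathfrak p$, define the subalgebra
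$$\mathfrak h(\alpha,\mathfrak v)=N_{\mathfrak s^0}(\mathfrak v)\oplus(\mathfrak s^1\ominus\mathfrak v)\oplus\bigoplus_{j\ge2}\mathfrak s^j .$$
This is a special case of the nilpotent construction of [BT13].

**Definition.** A *block* on $\Gamma\subset\Lambda$ is a subalgebra of $\mathfrak s_\Gamma$ of one of the following types.

- **(I) Hermann blocks.** Either $\mathfrak s_\Gamma$ is simple and the block is the fixed algebra of a nontrivial involution, or $\mathfrak s_\Gamma$ has two simple ideals and the block is the graph of an isomorphism between them.
- **(II) Five reductive exceptions.** These are $\mathfrak g_{2(2)}\subset\mathfrak{so}(3,4)$, $\ \mathfrak g_2(\mathbb C)\subset\mathfrak{so}(7,\mathbb C)$, $\ \mathfrak{su}(1,2)\subset\mathfrak g_{2(2)}$, $\ \mathfrak{sl}_3(\mathbb R)\subset\mathfrak g_{2(2)}$ and $\mathfrak{sl}_3(\mathbb C)\subset\mathfrak g_2(\mathbb C)$.
- **(III) Rank one blocks.** Here $\Gamma=\{\alpha\}$ and the block is $\mathfrak h(\alpha,\mathfrak v)$, where $[\mathfrak v,\mathfrak g_\alpha\ominus\mathfrak v]\neq0$ and $N_{\mathfrak s^0\cap\mathfrak k}(\mathfrak v)$ acts on $\mathfrak v$ with cohomogeneity one. The case $\dim\mathfrak v=1$ is allowed.
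- **(IV) Two nonreductive exceptions.** Here $\mathfrak s_\Gamma$ is $\mathfrak g_{2(2)}$ or $\mathfrak g_2(\mathbb C)$, $\alpha$ is the short simple root, and the block is $\mathfrak h(\alpha,\mathfrak s^1)=\mathfrak s^0\oplus\mathfrak s^2\oplus\mathfrak s^3$.

Blocks of types (II)–(IV) act on $B_\Gamma$ with cohomogeneity one [BT04, BT13]. In type (III), $B_\Gamma$ is a complex, quaternionic or octonionic hyperbolic space, and the possible $\mathfrak v$ are listed explicitly in [BB, BT07, DDR].

A *datum* $D$ consists of:

- a subset $\Phi=\Gamma_1\sqcup\dots\sqcup\Gamma_m$ of $\Lambda$, where $m\geq0$ and the $\Gamma_i$ are mutually orthogonal;
- a block $\mathfrak h_i$ on each $\Gamma_i$;
- a linear subspace $V\subset\mathfrak a_\Phi$.

Put
$$\mathfrak h_\Phi=\mathfrak h_1\oplus\dots\oplus\mathfrak h_m,\qquad \mathfrak h_D=\mathfrak h_\Phi\oplus V\oplus\mathfrak n_\Phi .$$

### Results

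**Theorem A.** *Let $M$ be any symmetric space of noncompact type. A closed connected subgroup of $G$ acts hyperpolarly if and only if one of its $G$-conjugates has the same orbits as $H_D$ for some datum $D$. The cohomogeneity of $H_D$ is*
$$\dim(\mathfrak a_\Phi\ominus V)+\sum_{i=1}^m\operatorname{cohom}(H_i,B_{\Gamma_i}).$$

If all components of $\Sigma$ have type $A$, $D$ or $E$, as for $SL_n(\mathbb R)/SO_n$, then only Hermann blocks occur.

**Theorem B.** *The actions of $H_D$ and $H_{D'}$ are orbit equivalent if and only if there is an isometry $f$ of $M$, fixing $o$ and preserving $\mathfrak a$ and $\Lambda$, such that:*

1. *$f(\Phi)=\Phi'$ and $f(V)=V'$;*
2. *for some $g\in S_{\Phi'}$, the map $gf$ sends the $H_\Phi$-orbits in $B_\Phi$ onto the $H'_{\Phi'}$-orbits in $B_{\Phi'}$.*

*In particular, the action determines $(\Phi,V)$ up to a symmetry of the Dynkin diagram.*

The cohomogeneity one case of Theorem A is the classification of [SS], which refines the main theorem of [BT13]. The case without singular orbits is the classification of [BDT]. Our proof uses none of these three theorems. Besides standard structure theory, it uses the following two results about irreducible $M$.

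**Theorem K** ([K11], based on [K02]). *A hyperpolar action of cohomogeneity at least two by a nontrivial connected reductive algebraic subgroup is orbit equivalent to a Hermann action, that is, the action of the connected fixed group of an involution of $\mathfrak g$.*

**Theorem BT** ([BT04]). *A totally geodesic singular orbit of a cohomogeneity one action is either reflective (the fixed set of an involutive isometry) or the singular orbit of one of the five actions in (II).*

Grading the normal space by a parabolic subalgebra is an idea from [BT13]. Decomposing $\mathfrak v$ into root spaces and aiming at a totally geodesic orbit is the strategy of [SS]. The main additional tools here are the algebraic hull of $H$ (Section 5) and the quartic identity (4) (Section 4).

## 2. Preliminaries

### Hyperpolar actions

Give $M$ the Killing metric. For $x=g\cdot o$, identify $T_xM$ with $\operatorname{Ad}(g)\mathfrak p$. The normal space of the orbit at $x$ is
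$$\nu_x(H)=\{\xi\in \operatorname{Ad}(g)\mathfrak p:\kappa(\xi,\mathfrak h)=0\}.$$
With $\pi=\frac12(1-\theta)$, the tangent space of $H\cdot o$ is $\pi(\mathfrak h)$.

If $\mathfrak f\subset\nu_x(H)$ is abelian, then $\operatorname{Ad}(\exp\mathfrak f)$ fixes $\mathfrak f$ pointwise. So the flat $\exp(\mathfrak f)\cdot x$ is everywhere orthogonal to the orbits. Also $\exp(\nu_x(H))\cdot x$ meets every orbit, since shortest geodesics between orbits are normal. Conversely, the normal space at a principal point of a hyperpolar action is the tangent space of a section. This gives the standard criterion:

> $H$ is hyperpolar if and only if $\nu_x(H)$ is abelian for some $x$.

In particular, a product action is hyperpolar exactly when its factors are. Passing to another $G$-invariant metric rescales $\kappa$ on each simple ideal, which does not affect the criterion. So using the Killing metric is no restriction, on $M$ or on a boundary component.

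Hermann actions are hyperpolar. Indeed, after conjugation the involution $\sigma$ commutes with $\theta$. A maximal abelian subspace $\mathfrak f$ of $\nu_o=\mathfrak p\cap\mathfrak g^{-\sigma}$ then meets all orbits of the slice representation, so $\exp(\mathfrak f)\cdot o$ is a section. Thus every block acts hyperpolarly.

**Lemma 1.** *Let $H$ be hyperpolar, $\nu=\nu_o(H)$ and $C=(H\cap K)^0$.*

(a) *If $F$ is a smooth $C$-invariant function on $\nu$, then $[\xi,\operatorname{grad}F(\xi)]=0$ for all $\xi\in\nu$.*

(b) *Mutually orthogonal $C$-invariant subspaces of $\nu$ commute.*

(c) *If $\mathfrak h'\supset\mathfrak h$ is a subalgebra with $\pi(\mathfrak h')=\pi(\mathfrak h)$, then $H'$ and $H$ have the same orbits.*

*Proof.* The slice representation is polar, and its sections are the tangent spaces $\mathfrak f$ of the sections through $o$ [PT, Theorem 4.6]. These subspaces are abelian.

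(a) For regular $\xi$, the normal space of $C\cdot\xi$ at $\xi$ is such an $\mathfrak f$. It contains $\xi$ and $\operatorname{grad}F(\xi)$. Regular vectors are dense.

(b) Let the subspaces be $\nu'$ and $\nu''$. Apply (a) to the squared norm of the projection onto $\nu'$, at $\xi'+\xi''$ with $\xi'\in\nu'$ and $\xi''\in\nu''$.

(c) We have $\kappa(\mathfrak f,\mathfrak h')=0$, so the section $\exp(\mathfrak f)\cdot o$ is orthogonal to the $H'$-orbits too. Hence the orbits of $H$ and $H'$ have the same tangent space at each $H$-principal point of the section, and therefore at every $H$-principal point. By density, the Killing fields of $\mathfrak h'$ annihilate all smooth $H$-invariant functions on $M$. These functions separate the $H$-orbits because the action is proper. ∎

The next lemma is the canonical extension of [BT13]; compare [BDT, DV].

**Lemma 2.** *Let $H_\Phi\subset S_\Phi$ be any closed connected subgroup, $V\subset\mathfrak a_\Phi$ and $E=\mathfrak a_\Phi\ominus V$. Then $H=H_\Phi\exp(V)N_\Phi$ is a closed subgroup. Its orbits depend only on $V$ and on the $H_\Phi$-orbits in $B_\Phi$, and do not change if $\mathfrak c_\Phi$ is added to $\mathfrak h$. Every orbit contains a point $x=a\cdot y$ with $a\in A_\Phi$ and $y\in B_\Phi$, and at such a point*
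$$\nu_x(H)=\nu_y(H_\Phi)\oplus E,$$
*where the first summand is the normal space in $B_\Phi$. So $H$ is hyperpolar on $M$ if and only if $H_\Phi$ is hyperpolar on $B_\Phi$.*

*Proof.* Closedness follows from the Langlands decomposition. The map $N_\Phi\times A_\Phi\times B_\Phi\to M$, $(n,a,y)\mapsto na\cdot y$, is a diffeomorphism. In these coordinates the orbits are $N_\Phi\times a\exp(V)\times H_\Phi y$. The group $\exp\mathfrak c_\Phi$ acts only on the first coordinate.

Since $\mathfrak n_\Phi\subset\mathfrak h$, normal vectors lie in the $\kappa$-annihilator of $\mathfrak n_\Phi$, which is $\mathfrak q_\Phi$. The formula now follows from $\mathfrak q_\Phi\cap T_xM=T_yB_\Phi\oplus\mathfrak a_\Phi$. ∎

Blocks are algebraic subalgebras, so their groups are closed. Lemma 2 therefore proves the "if" part of Theorem A and the cohomogeneity formula.

### Root spaces

We use $\operatorname{ad}(X)^*=-\operatorname{ad}(\theta X)$ and
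$$4[\pi X,\pi Y]=(1+\theta)\big([X,Y]-[X,\theta Y]\big).\tag{1}$$
For $X\in\mathfrak g_\beta$ we have $[\theta X,X]=|X|^2\beta^\sharp$, where $\beta^\sharp\in\mathfrak a$ is dual to $\beta$. For $Y\in\mathfrak g_\gamma$, apply the Jacobi identity to $|[X,Y]|^2=-\langle[\theta X,[X,Y]],Y\rangle$. This gives
$$|[X,Y]|^2=|[\theta X,Y]|^2-\langle\beta,\gamma\rangle|X|^2|Y|^2.\tag{2}$$
In particular, nonzero root vectors whose roots have negative inner product never commute.

For $\alpha\in\Lambda\setminus\Phi$, let $\mathfrak n^\alpha\subset\mathfrak n_\Phi$ be the $\mathfrak a_\Phi$-weight space of weight $\alpha|_{\mathfrak a_\Phi}$. The simple root spaces generate $\mathfrak n_\emptyset$. Consequently the spaces $\mathfrak n^\alpha$ generate $\mathfrak n_\Phi$, and $\mathfrak n^\alpha$ is generated from $\mathfrak g_\alpha$ by the operators $\operatorname{ad}\mathfrak g_\delta$ with $\delta\in\Phi$.

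For an $\mathfrak a$-invariant subspace $\mathfrak v$ we write $\mathfrak v_\beta=\mathfrak v\cap\mathfrak g_\beta$. A subspace invariant under $\mathfrak l_\Phi\cap\mathfrak p$ is invariant under $\mathfrak a$ and $\mathfrak s_\Phi$, and so is its orthogonal complement.

**Lemma 3.** *Let $0\ne\mathfrak v\subset\mathfrak n^\alpha$ be invariant under $\mathfrak l_\Phi\cap\mathfrak p$. Then $\mathfrak v_\beta\ne0$ for every root $\beta$ occurring in $\mathfrak n^\alpha$.*

*Proof.* If $\mathfrak v_\alpha=0$, then the invariant subspace $\mathfrak n^\alpha\ominus\mathfrak v$ contains $\mathfrak g_\alpha$ and so equals $\mathfrak n^\alpha$. This is a contradiction.

Now use induction on the height. For $\beta\ne\alpha$ there is $\delta\in\Phi$ such that the $\delta$-string through $\beta$ is $\beta-p\delta,\dots,\beta+q\delta$ with $p\ge1$. Take nonzero $X\in\mathfrak v_{\beta-p\delta}$ and $Y\in\mathfrak g_\delta$. For the $\mathfrak{sl}_2$ generated by $Y$ and $\theta Y$, the vector $X$ is a lowest weight vector of weight $-(p+q)$. Hence $0\ne(\operatorname{ad}Y)^pX\in\mathfrak v_\beta$. ∎

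## 3. Actions with a totally geodesic orbit

**Proposition 4.** *Let $H$ be hyperpolar with $H\cdot o$ totally geodesic. Then $\mathfrak g$ splits into ideals so that $H$ has the same orbits as a product of subgroups, one for each ideal. The Lie algebra of each factor is the whole ideal or a block of type (I) or (II) in it.*

*Proof.* Put $\mathfrak t=\pi(\mathfrak h)$ and $\nu=\mathfrak p\ominus\mathfrak t$. By Lemma 1(c), we may replace $H$ by the connected stabilizer of $H\cdot o$. Then
$$\mathfrak h=N_{\mathfrak k}(\mathfrak t)\oplus\mathfrak t.\tag{3}$$

*Splitting.* Write $\mathfrak g=\bigoplus_i\mathfrak g_{(i)}$ with simple ideals $\mathfrak g_{(i)}$. The projection $\mathfrak h_{(i)}$ of $\mathfrak h$ to $\mathfrak g_{(i)}$ is $\theta$-stable. Let $I$ be the set of $i$ with $\mathfrak h_{(i)}\ne\mathfrak g_{(i)}$. For $i\in I$ put
$$\mathfrak m_i=\mathfrak g_{(i)}\ominus\mathfrak h_{(i)},\qquad \nu_i=\mathfrak m_i\cap\mathfrak p=\nu\cap\mathfrak g_{(i)}.$$
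Let $\nu'=\nu\ominus\bigoplus_{i\in I}\nu_i$.

Take $\xi\in\nu'$ and $i\in I$. The component $\xi_i$ of $\xi$ lies in $\mathfrak h_{(i)}\cap\mathfrak p$, and it commutes with $\nu_i$ by Lemma 1(b). For $Y\in\mathfrak m_i\cap\mathfrak k$ we have $[\xi_i,Y]\in\nu_i$ and $\langle[\xi_i,Y],\nu_i\rangle=\langle Y,[\xi_i,\nu_i]\rangle=0$. So $\xi_i$ belongs to
$$\{X\in\mathfrak h_{(i)}:[X,\mathfrak m_i]=0\}.$$
This set is normalized by $\mathfrak h_{(i)}$ and by $\mathfrak m_i$, so it is a proper ideal of $\mathfrak g_{(i)}$. Hence $\xi_i=0$.

Thus $\nu'\subset\mathfrak g'=\bigoplus_{i\notin I}\mathfrak g_{(i)}$. Let $\mathfrak h'$ be the projection of $\mathfrak h$ to $\mathfrak g'$. The $\theta$-stable algebra $\mathfrak h'\oplus\bigoplus_{i\in I}\mathfrak h_{(i)}$ contains $\mathfrak h$ and is orthogonal to $\nu$. By (3) it equals $\mathfrak h$.

*Diagonals.* The algebra $\mathfrak h'$ projects onto every simple ideal of $\mathfrak g'$. So it is semisimple, and each simple ideal of $\mathfrak g'$ is the image of exactly one simple ideal of $\mathfrak h'$. Therefore $\mathfrak h'$ is a direct sum of diagonals, each in a sum of $d\ge1$ isomorphic simple ideals. The identifications between these ideals commute with $\theta$.

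If $d\geq3$, the normal vectors $(X,-X,0,\dots)$ and $(Y,Y,-2Y,0,\dots)$ form two orthogonal $C$-invariant subspaces that do not commute. This contradicts Lemma 1(b). So $d=1$, which gives a whole ideal, or $d=2$, which gives a block of type (I).

*The simple case.* It remains to treat simple $\mathfrak g$ and a proper subalgebra of the form (3). Its normalizer is $\theta$-stable and meets $\mathfrak k$ in $N_{\mathfrak k}(\mathfrak t)$. Suppose $\xi\in\nu$ normalizes $\mathfrak h$. Then $[\mathfrak h,\xi]\subset\mathfrak h\cap(\mathfrak g\ominus\mathfrak h)=0$. So $C$ fixes $\xi$, and Lemma 1(b) gives $[\xi,\nu]=0$. Hence $[\xi,\mathfrak p]=0$ and $\xi=0$.

So $\mathfrak h$ is self-normalizing, and hence algebraic. Being $\theta$-stable, it is reductive. In cohomogeneity at least two, Theorem K gives type (I).

In cohomogeneity one we use Theorem BT, together with the fact that a totally geodesic hypersurface is reflective, since its tangent and normal spaces are Lie triple systems. If $H\cdot o$ is reflective, then (3) is the fixed algebra of the reflection, which is of type (I). Otherwise the orbits are $H\cdot o$ and the tubes around it, and these are the orbits of a block of type (II). ∎

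## 4. Hyperpolar nilpotent constructions

**Proposition 5.** *Let $\mathfrak g=\bigoplus_j\mathfrak g^j$ be simple, graded by the coefficient of $\alpha\in\Lambda$. Let $0\neq\mathfrak v\subset\mathfrak g^1$ be invariant under $\mathfrak g^0\cap\mathfrak p$. Suppose that $\mathfrak h=\mathfrak h(\alpha,\mathfrak v)$ acts hyperpolarly. Then $H\cdot o$ is totally geodesic, or $\mathfrak h$ is a block of type (III) or (IV).*

*Proof.* Put $\Phi=\Lambda\setminus\{\alpha\}$, $\mathfrak w^1=\mathfrak g^1\ominus\mathfrak v$ and $\mathfrak w=\mathfrak n_\Phi\ominus\mathfrak v$. Let $\Sigma^1$ be the set of roots occurring in $\mathfrak g^1$. The tangent space of $H\cdot o$ is $(\mathfrak g^0\cap\mathfrak p)\oplus\pi(\mathfrak w)$, and the normal space is $\pi(\mathfrak v)$.

**Step 1. If $[\mathfrak v,\mathfrak w]=0$, then $H\cdot o$ is totally geodesic.**

The Killing field of $X\in\mathfrak h$ has covariant derivative $\frac12\operatorname{ad}(X+\theta X)$ at $o$. So the second fundamental form vanishes if one argument lies in $\mathfrak g^0\cap\mathfrak p$. For $X,Y\in\mathfrak w$ and $Z\in\mathfrak v$, the number $\langle II(\pi X,\pi Y),\pi Z\rangle$ is a constant multiple of
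$$\langle[X+\theta X,Y-\theta Y],Z\rangle=-\langle Y,[X,Z]\rangle-\langle X,[Y,Z]\rangle=0 .$$
The terms $[X,Y]$ and $[\theta X,\theta Y]$ drop out because they have no component of degree one.

This settles rank one. There the action is not transitive and flats have dimension at most one, so the action and its slice representation have cohomogeneity one. If $[\mathfrak v,\mathfrak w^1]\ne0$, we have type (III). Otherwise Step 1 applies. From now on the rank is at least two.

**Step 2. If $\beta,\gamma\in\Sigma^1$ and $\langle\beta,\gamma\rangle<0$, then $\beta-\gamma\in\Sigma$.**

For $Z\in\mathfrak v$ put $\mu(Z)=[\theta Z,Z]\in\mathfrak g^0\cap\mathfrak p$. The polynomial $F(Z)=|\mu(Z)|^2$ on $\mathfrak v$ is $C$-invariant, and
$$dF_Z(Y)=2\langle\mu(Z),[\theta Y,Z]+[\theta Z,Y]\rangle=4\langle[\mu(Z),Z],Y\rangle .$$
By hypothesis $[\mu(Z),Z]\in\mathfrak v$, so $\operatorname{grad}F(Z)=4[\mu(Z),Z]$. The map $\pi:\mathfrak v\to\nu_o(H)$ is an equivariant homothety. By Lemma 1(a), $\pi Z$ therefore commutes with $\pi[\mu(Z),Z]$. The degree two component of (1) gives
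$$\big[Z,[\mu(Z),Z]\big]=0\qquad\text{for all }Z\in\mathfrak v.\tag{4}$$

Suppose $\langle\beta,\gamma\rangle<0$ and $\beta-\gamma\notin\Sigma$. By Lemma 3 there are nonzero $X\in\mathfrak v_\beta$ and $Y\in\mathfrak v_\gamma$. For $Z=X+Y$ we have $\mu(Z)=|X|^2\beta^\sharp+|Y|^2\gamma^\sharp$. So (4) becomes
$$\big(|X|^2\langle\gamma-\beta,\beta\rangle+|Y|^2\langle\gamma-\beta,\gamma\rangle\big)\,[X,Y]=0 .$$
The bracket is nonzero by (2). Since $\langle\gamma-\beta,\gamma\rangle>0$, the coefficient is positive once $Y$ is scaled to be long enough. This is a contradiction.

**Step 3. The root system $G_2$.**

Here $\mathfrak g$ is $\mathfrak g_{2(2)}$ or $\mathfrak g_2(\mathbb C)$. Write $\Lambda=\{\alpha,\delta\}$. If $\alpha$ is long, then $\alpha$ and $\alpha+3\delta$ contradict Step 2. If $\alpha$ is short, then $\mathfrak g^1$ is the standard module of $\mathfrak s_\Phi=\mathfrak{sl}_2(\mathbb R)$ or $\mathfrak{sl}_2(\mathbb C)$. This module is irreducible over $\mathbb R$. Hence $\mathfrak v=\mathfrak g^1$, which is type (IV).

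**Step 4. In all other cases $[\mathfrak v,\mathfrak w]=0$.**

Distinct roots in $\Sigma^1$ are not proportional. If $\beta,\gamma\in\Sigma^1$ had $\langle\beta,\gamma\rangle<0$, then by Step 2 the $\gamma$-string through $\beta$ would contain $\beta-\gamma,\ \beta,\ \beta+\gamma,\ \beta+2\gamma$. Such strings occur only in $G_2$. Therefore
$$\langle\beta,\gamma\rangle\ge0\qquad\text{for all }\beta,\gamma\in\Sigma^1.\tag{5}$$

It follows that $\mathfrak g^3=0$. In type $BC$ this holds because all coefficients of the highest root equal $2$. In the reduced case, a root in $\mathfrak g^3$ is a sum of three roots of $\Sigma^1$. By (5), its squared length would be at least three times that of a shortest root, which again occurs only in $G_2$.

So it suffices to show that $U=[\mathfrak v,\mathfrak w^1]$ is zero. We may assume $\mathfrak w^1\ne0$.

Let $\beta\ne\gamma$ in $\Sigma^1$, $X\in\mathfrak v_\beta$ and $Y\in\mathfrak w^1_\gamma$. Then $[\theta X,Y]\in\mathfrak g_{\gamma-\beta}\subset\mathfrak s_\Phi$. For $P\in\mathfrak s_\Phi$ we have
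$$\langle[\theta X,Y],P\rangle=-\langle Y,[X,P]\rangle=0,$$
because $[X,P]\in\mathfrak v$. Thus $[\theta X,Y]=0$. Now (2) and (5) give $[X,Y]=0$. By Lemma 3, $X$ and $Y$ can both be chosen nonzero, so (2) also gives $\langle\beta,\gamma\rangle=0$.

Hence the roots in $\Sigma^1$ are mutually orthogonal, and every $\mathfrak a$-weight of the $\mathfrak s_\Phi$-module $U$ has the form $2\beta$ with $\beta\in\Sigma^1$.

Suppose $2\beta$ is such a weight. Then $\beta$ is not orthogonal to $\Phi$. For $\beta=\alpha$ this holds because the Dynkin diagram is connected and the rank is at least two. For $\beta\neq\alpha$ it holds because $\beta-\alpha\in\operatorname{span}\Phi$ and $\langle\beta,\beta-\alpha\rangle=|\beta|^2$.

Choose $\delta\in\pm\Phi$ with $\langle\beta,\delta\rangle<0$. By (2), $2\beta+\delta$ is a weight of $U$, so it equals $2\gamma$ for some $\gamma\in\Sigma^1$. This is impossible, because a simple root is not divisible by $2$ in the root lattice. So $U=0$, and Step 1 finishes the proof. ∎

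## 5. Proof of Theorem A

Let $H$ be hyperpolar. We use four standard facts about linear algebraic groups over $\mathbb R$.

- **(F1)** If $\bar{\mathfrak h}$ is the algebraic hull of $\mathfrak h$, then $[\bar{\mathfrak h},\bar{\mathfrak h}]=[\mathfrak h,\mathfrak h]$ [Bo, §7].
- **(F2)** An algebraic group is the semidirect product of a reductive Levi subgroup and its unipotent radical. Every reductive subgroup lies in a Levi subgroup [M56].
- **(F3)** In a connected reductive group, the normalizer of a nontrivial unipotent subgroup lies in a proper parabolic subgroup [BoT].
- **(F4)** A chain of reductive algebraic subalgebras of $\mathfrak g$ is preserved by some Cartan involution [M55], [BH, §1].

**Step 1. Choice of the base point.**

Let $\mathfrak q$ be minimal among the parabolic subalgebras containing $\mathfrak h$, allowing $\mathfrak q=\mathfrak g$. Then $\bar{\mathfrak h}\subset\mathfrak q$. By (F2), $\bar{\mathfrak h}=\mathfrak r\oplus\mathfrak u$, where $\mathfrak u$ is the Lie algebra of the unipotent radical and $\mathfrak r$ is reductive and contained in a Levi subalgebra $\mathfrak l$ of $\mathfrak q$.

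Conjugate so that $\mathfrak q=\mathfrak q_\Phi$. The group $Q_\Phi$ is transitive on $M$. So by (F4) we can conjugate further within $Q_\Phi$ to make $\mathfrak r$ and $\mathfrak l$ stable under $\theta$. Then $\mathfrak l=\mathfrak q_\Phi\cap\theta\mathfrak q_\Phi=\mathfrak l_\Phi$.

Minimality of $\mathfrak q$ has two consequences.

- We have $\mathfrak u\subset\mathfrak n_\Phi$. Otherwise (F3), applied modulo $\mathfrak n_\Phi$, would give a smaller parabolic subalgebra containing $\mathfrak h$.
- The $\mathfrak p$-part $\mathfrak z$ of the centre of $\mathfrak r$ lies in $\mathfrak a_\Phi$. Indeed, for $Z\in\mathfrak z\setminus\mathfrak a_\Phi$, the nonnegative eigenspaces of $\operatorname{ad}Z$ on $\mathfrak l_\Phi$ together with $\mathfrak n_\Phi$ would span a smaller one.

Put $\mathfrak t=[\mathfrak r,\mathfrak r]\cap\mathfrak p$. This is a Lie triple system in $\mathfrak b_\Phi$, and $\mathfrak t\subset\mathfrak h$ by (F1). We have $\mathfrak r\cap\mathfrak p=\mathfrak t\oplus\mathfrak z$. Let $V\subset\mathfrak z$ be the orthogonal projection of $\mathfrak h$ to $\mathfrak a_\Phi$, and let $E=\mathfrak a_\Phi\ominus V$. Then
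$$\mathfrak h\subset(\mathfrak r\cap\mathfrak k)\oplus\mathfrak t\oplus V\oplus\mathfrak u.\tag{6}$$

**Step 2. The normal space is graded.**

Let $\nu=\nu_o(H)$ and $C=(H\cap K)^0$. Since $\mathfrak h\cap\mathfrak k\subset\mathfrak l_\Phi$, the group $C$ centralizes $\mathfrak a_\Phi$. It preserves $\mathfrak b_\Phi$ and each $\mathfrak a_\Phi$-weight space in $\mathfrak n_\Phi$.

By (6), $E\subset\nu$. Every line in $E$ is $C$-invariant, so Lemma 1(b) gives
$$[E,\nu]=0.\tag{7}$$

Let $\mathfrak n'=[E,\mathfrak n_\Phi]$. By (7), $\pi(\mathfrak n')$ is orthogonal to $\nu$, so $\pi(\mathfrak n')\subset\pi(\mathfrak h)$. Since $\pi$ is injective on $\mathfrak b_\Phi\oplus\mathfrak a_\Phi\oplus\mathfrak n_\Phi$, (6) gives $\mathfrak n'\subset\mathfrak u$. Hence $E$ normalizes $\mathfrak u$. So does $V\subset\mathfrak r$, and therefore $\mathfrak u$ is $\mathfrak a_\Phi$-invariant.

Some element of $\mathfrak a_\Phi$ acts invertibly on $\mathfrak n_\Phi$. With (F1) this yields
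$$\mathfrak u=[V,\mathfrak u]+[E,\mathfrak u]\subset\mathfrak h+\mathfrak n' .$$
So $\pi(\mathfrak h)$ contains $\pi(\mathfrak u)$. It also contains $\mathfrak t$ and projects onto $V$. Together with (6) we obtain
$$\pi(\mathfrak h)=\mathfrak t\oplus V\oplus\pi(\mathfrak u),\qquad \nu=\nu_B\oplus E\oplus\pi(\mathfrak v),\tag{8}$$
where $\nu_B=\mathfrak b_\Phi\ominus\mathfrak t$ and $\mathfrak v=\mathfrak n_\Phi\ominus\mathfrak u$.

Decompose $\mathfrak v=\bigoplus_\lambda\mathfrak v^\lambda$ into $\mathfrak a_\Phi$-weight spaces. The spaces $\nu_B$, $E$ and $\pi(\mathfrak v^\lambda)$ are mutually orthogonal. Each is the intersection of $\nu$ with a $C$-invariant subspace of $\mathfrak p$, so they commute with one another by Lemma 1(b).

For $\xi\in\mathfrak l_\Phi\cap\mathfrak p$ and $X\in\mathfrak n_\Phi$ we have $2[\xi,\pi X]=(1+\theta)[\xi,X]$, and $1+\theta$ is injective on $\mathfrak n_\Phi$. Hence
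$$[\nu_B\oplus E,\mathfrak v]=0.\tag{9}$$
For $\lambda\ne\lambda'$ the four weights $\pm\lambda\pm\lambda'$ are distinct. So (1) gives
$$[\mathfrak v^\lambda,\mathfrak v^{\lambda'}]=[\theta\mathfrak v^\lambda,\mathfrak v^{\lambda'}]=0.\tag{10}$$

**Step 3. Only simple weights occur.**

The operators in $\operatorname{ad}\mathfrak t$ are symmetric and preserve $\mathfrak u$, so they preserve $\mathfrak v$. By (9), $\mathfrak v$ is then invariant under $\mathfrak b_\Phi=\mathfrak t\oplus\nu_B$. So each $\mathfrak v^\lambda$ is invariant under $\mathfrak l_\Phi\cap\mathfrak p$.

We claim that $\mathfrak v$ is orthogonal to
$$[\mathfrak n_\Phi,\mathfrak n_\Phi]=[\mathfrak u,\mathfrak u]+[\mathfrak v,\mathfrak n_\Phi].$$
The first summand lies in $\mathfrak u$. For the second, let $X\in\mathfrak v^\lambda$, $Y\in\mathfrak n_\Phi$ and $Z\in\mathfrak v^{\lambda'}$. Then $\langle[X,Y],Z\rangle=-\langle Y,[\theta X,Z]\rangle$. For $\lambda\ne\lambda'$ this vanishes by (10). For $\lambda=\lambda'$ it vanishes because $[\theta X,Z]\in\mathfrak l_\Phi$. This proves the claim.

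Since the spaces $\mathfrak n^\alpha$ generate $\mathfrak n_\Phi$, there is a subset $J\subset\Lambda\setminus\Phi$ with
$$\mathfrak v=\bigoplus_{\alpha\in J}\mathfrak v^\alpha,\qquad 0\ne\mathfrak v^\alpha\subset\mathfrak n^\alpha .$$
Lemma 3 applies to each $\mathfrak v^\alpha$.

**Step 4. The pieces lie in orthogonal subdiagrams.**

For $\alpha\in J$, let $\Gamma_\alpha$ be the connected component of $\alpha$ in $\Phi\cup\{\alpha\}$.

Suppose that $\alpha\neq\alpha'$ and that $\Gamma_\alpha$ and $\Gamma_{\alpha'}$ are not orthogonal. Then the Dynkin diagram contains a path from $\alpha$ to $\alpha'$ with all interior vertices in $\Phi$. Let $\beta$ be the sum of its vertices other than $\alpha'$. This is a root occurring in $\mathfrak n^\alpha$, and $\langle\beta,\alpha'\rangle<0$. Lemma 3 and (2) give $[\mathfrak v^\alpha,\mathfrak v^{\alpha'}]\ne0$, contradicting (10).

So the $\Gamma_\alpha$ are distinct connected components of $\Psi=\Phi\cup J$. The remainder $\Gamma_0=\Psi\setminus\bigcup_\alpha\Gamma_\alpha$ is the union of the components of $\Phi$ that are orthogonal to $J$.

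The kernel of the representation of $\mathfrak s_\Phi$ on $\mathfrak v$ is an ideal $\mathfrak s_\Gamma$, where $\Gamma$ is a union of components of $\Phi$. For $\alpha\in J$ we have $\mathfrak v\cap\mathfrak g_\alpha\ne0$, so $\alpha$ vanishes on $\mathfrak s_\Gamma\cap\mathfrak a$. Thus $\Gamma\subset\Gamma_0$. By (9) the kernel contains $\nu_B$, and each $\alpha\in J$ vanishes on $E$. Therefore
$$\nu_B\subset\mathfrak b_{\Gamma_0},\qquad E\subset\mathfrak a_\Psi.\tag{11}$$

**Step 5. Assembly.**

For $\alpha\in J$, grade $\mathfrak s_{\Gamma_\alpha}=\bigoplus_j\mathfrak s_\alpha^j$ by the coefficient of $\alpha$. Roots have connected support, so $\mathfrak s_\alpha^1=\mathfrak n^\alpha$. We have
$$\mathfrak l_\Phi=\mathfrak c_\Psi\oplus\mathfrak a_\Psi\oplus\mathfrak s_{\Gamma_0}\oplus\bigoplus_{\alpha\in J}\mathfrak s^0_\alpha,\qquad \mathfrak n_\Phi=\mathfrak n_\Psi\oplus\bigoplus_{\alpha\in J,\ j\ge1}\mathfrak s_\alpha^j .$$
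The first of these is a direct sum of $\theta$-stable ideals.

Let $\mathfrak t_0=\mathfrak t\cap\mathfrak s_{\Gamma_0}$. This is a Lie triple system, and it equals $\mathfrak b_{\Gamma_0}\ominus\nu_B$ by (11). Define
$$\mathfrak h_0=N_{\mathfrak k\cap\mathfrak s_{\Gamma_0}}(\mathfrak t_0)\oplus\mathfrak t_0,\qquad \mathfrak h_\alpha=\mathfrak h(\alpha,\mathfrak v^\alpha)\subset\mathfrak s_{\Gamma_\alpha}.$$
These are Lie algebras of closed subgroups. Consider the subalgebra
$$\mathfrak h'=\mathfrak c_\Psi\oplus\mathfrak h_0\oplus\bigoplus_{\alpha\in J}\mathfrak h_\alpha\oplus(\mathfrak a_\Psi\ominus E)\oplus\mathfrak n_\Psi .$$
It is the sum of its intersections with $\mathfrak n_\Phi$, with $\mathfrak l_\Phi\cap\mathfrak p$ and with $\mathfrak l_\Phi\cap\mathfrak k$. These intersections are, respectively:

- $\mathfrak n_\Phi\ominus\mathfrak v=\mathfrak u$;
- $(\mathfrak l_\Phi\cap\mathfrak p)\ominus(\nu_B\oplus E)=\mathfrak t\oplus V$;
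- the common normalizer in $\mathfrak l_\Phi\cap\mathfrak k$ of $\mathfrak t_0$ and all the $\mathfrak v^\alpha$.

The third contains $\mathfrak r\cap\mathfrak k$, because $\mathfrak r\cap\mathfrak k$ normalizes $\mathfrak t$ and $\mathfrak u$. By (6) and (8), we get $\mathfrak h\subset\mathfrak h'$ and $\pi(\mathfrak h')=\pi(\mathfrak h)$. So $H$ and $H'$ have the same orbits by Lemma 1(c).

By Lemma 2 we may drop $\mathfrak c_\Psi$, and each of $\mathfrak h_0$ and the $\mathfrak h_\alpha$ acts hyperpolarly on its boundary component. The orbit of $\mathfrak h_0$ through $o$ is totally geodesic. By Proposition 5, each $\mathfrak h_\alpha$ either has a totally geodesic orbit through $o$ or is a block of type (III) or (IV). Apply Proposition 4 to the factors with a totally geodesic orbit. By Lemma 2, $H$ then has the same orbits as the group with Lie algebra
$$\mathfrak h_1\oplus\dots\oplus\mathfrak h_m\oplus\mathfrak s_\Xi\oplus(\mathfrak a_\Psi\ominus E)\oplus\mathfrak n_\Psi .$$
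Here $\Psi=\Gamma_1\sqcup\dots\sqcup\Gamma_m\sqcup\Xi$ is an orthogonal decomposition and $\mathfrak h_i$ is a block on $\Gamma_i$.

Finally, replace $\mathfrak s_\Xi$ by its Iwasawa subalgebra $\mathfrak s_\Xi\cap(\mathfrak a\oplus\mathfrak n_\emptyset)$. This is also transitive on $B_\Xi$, so the orbits do not change. The resulting algebra is $\mathfrak h_D$ for the datum with subset $\Psi\setminus\Xi$, blocks $\mathfrak h_i$ and subspace $\mathfrak a_{\Psi\setminus\Xi}\ominus E$. ∎

## 6. Proof of Theorem B

The conditions are sufficient by the description of the orbits in Lemma 2.

For necessity, let $\mathfrak j(H)\subset\mathfrak g$ be the subalgebra generated by all the normal spaces $\nu_x(H)$, $x\in M$. It depends only on the orbits, and it is normalized by $\mathfrak h$. Every isometry of $M$ induces an automorphism of $\mathfrak g$ and so preserves the Killing metric. Hence an orbit equivalence carries $\mathfrak j(H_D)$ to $\mathfrak j(H_{D'})$.

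**Claim 1.** *For a block on $\Gamma$, acting on $B_\Gamma$, the normal spaces generate $\mathfrak s_\Gamma$.*

The normalizer in $\mathfrak s_\Gamma$ of the subalgebra they generate contains the block and its normal space at $o$.

In types (I) and (II), conjugate the block to be $\theta$-stable. The normalizer then contains $\mathfrak b_\Gamma$, which generates $\mathfrak s_\Gamma$.

In types (III) and (IV), the normalizer contains $\mathfrak s^0\cap\mathfrak p$ and $\pi(\mathfrak v)$, and hence $\mathfrak v$ and $\theta\mathfrak v$. So it contains all positive root spaces of $\mathfrak s_\Gamma$, and a root $\mathfrak{sl}_2$ for each simple root. It is therefore invariant under representatives of the whole Weyl group, and so contains every root space.

In all cases the normal spaces generate a nonzero ideal. For a diagonal block this ideal projects nontrivially to both factors. This proves Claim 1.

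**Claim 2.** *Put $E=\mathfrak a_\Phi\ominus V$ and $\Psi=\Phi\cup\{\alpha\in\Lambda:\alpha\perp\Phi,\ \alpha|_E=0\}$. Then*
$$\mathfrak j(H_D)=\mathfrak s_\Phi\oplus E\oplus\mathfrak n_\Psi .$$

The right side is an ideal of $\mathfrak q_\Psi$, and $\mathfrak h_D\subset\mathfrak q_\Psi$. By Lemma 2 it contains a normal space of each orbit, hence all normal spaces.

Conversely, $\mathfrak j=\mathfrak j(H_D)$ contains $\mathfrak s_\Phi\oplus E$ by Lemma 2 and Claim 1. It is normalized by $\mathfrak s_\Phi$ and $\mathfrak n_\Phi$, hence by $\mathfrak n_\emptyset$. A root $\alpha\in\Lambda\setminus\Psi$ is nonzero on $(\mathfrak s_\Phi\cap\mathfrak a)\oplus E$, so $\mathfrak g_\alpha\subset\mathfrak j$. These root spaces generate $\mathfrak n_\Psi$ as an ideal of $\mathfrak n_\emptyset$. This proves Claim 2.

In particular, $\mathfrak n_\Psi$ is the radical of the form $\kappa|_{\mathfrak j\times\mathfrak j}$, and $\mathfrak q_\Psi$ is its $\kappa$-annihilator.

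Now let $f_1$ be an orbit equivalence from $H_D$ to $H_{D'}$, and use primes for the objects attached to $D'$. Then $f_1\mathfrak q_\Psi=\mathfrak q_{\Psi'}$. The connected group $Q_{\Psi'}$ is transitive on the minimal parabolic subalgebras contained in $\mathfrak q_{\Psi'}$. Its subgroup $A_\emptyset N_\emptyset$ normalizes $\mathfrak q_\emptyset$ and is transitive on $M$. So we can write $f_1=qf$, where $q\in Q_{\Psi'}$ and $f$ fixes $o$ and preserves $\mathfrak q_\emptyset$. Then $f$ preserves $\mathfrak a=\mathfrak q_\emptyset\cap\mathfrak p$ and $\Lambda$.

Since $\mathfrak j'$ is an ideal of $\mathfrak q_{\Psi'}$, we have $f\mathfrak j=\mathfrak j'$. As $f$ commutes with $\theta$, it maps $\mathfrak j\cap\theta\mathfrak j=\mathfrak s_\Phi\oplus E$ onto $\mathfrak s_{\Phi'}\oplus E'$. This gives condition 1.

The ideal $\mathfrak d=\mathfrak q_{\Psi'}\ominus(\mathfrak s_{\Phi'}\oplus E')$ of $\mathfrak q_{\Psi'}$ is $\kappa$-orthogonal to $\mathfrak j'$. So its connected group preserves every $H_{D'}$-orbit. The group $\exp E'$ normalizes $H_{D'}$. Write $q=deg$, with $d$ in the group of $\mathfrak d$, $e\in\exp E'$ and $g\in S_{\Phi'}$. Then $gf=e^{-1}d^{-1}f_1$ is an orbit equivalence that maps $B_\Phi$ onto $B_{\Phi'}$. The nonempty intersections of $H_D$-orbits with $B_\Phi$ are exactly the $H_\Phi$-orbits, and likewise for $D'$. This gives condition 2. ∎

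## References

- [BB] J. Berndt, M. Brück, *Cohomogeneity one actions on hyperbolic spaces*, J. reine angew. Math. 541 (2001).
- [BDT] J. Berndt, J. C. Díaz-Ramos, H. Tamaru, *Hyperpolar homogeneous foliations on symmetric spaces of noncompact type*, J. Differential Geom. 86 (2010).
- [BT03] J. Berndt, H. Tamaru, *Homogeneous codimension one foliations on noncompact symmetric spaces*, J. Differential Geom. 63 (2003).
- [BT04] J. Berndt, H. Tamaru, *Cohomogeneity one actions on noncompact symmetric spaces with a totally geodesic singular orbit*, Tohoku Math. J. 56 (2004).
- [BT07] J. Berndt, H. Tamaru, *Cohomogeneity one actions on noncompact symmetric spaces of rank one*, Trans. Amer. Math. Soc. 359 (2007).
- [BT13] J. Berndt, H. Tamaru, *Cohomogeneity one actions on symmetric spaces of noncompact type*, J. reine angew. Math. 683 (2013); arXiv:1006.1980.
- [Bo] A. Borel, *Linear Algebraic Groups*, 2nd ed., Springer, 1991.
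- [BH] A. Borel, Harish-Chandra, *Arithmetic subgroups of algebraic groups*, Ann. of Math. 75 (1962).
- [BoT] A. Borel, J. Tits, *Éléments unipotents et sous-groupes paraboliques de groupes réductifs I*, Invent. Math. 12 (1971).
- [DDO] J. C. Díaz-Ramos, M. Domínguez-Vázquez, T. Otero, *Cohomogeneity one actions on symmetric spaces of noncompact type and higher rank*, arXiv:2202.05138.
- [DDR] J. C. Díaz-Ramos, M. Domínguez-Vázquez, A. Rodríguez-Vázquez, *Homogeneous and inhomogeneous isoparametric hypersurfaces in rank one symmetric spaces*, J. reine angew. Math. 779 (2021).
- [DL] J. C. Díaz-Ramos, J. M. Lorenzo-Naveiro, *Polar homogeneous foliations on symmetric spaces of rank one*, arXiv:2606.27912.
- [DV] M. Domínguez-Vázquez, *Canonical extension of submanifolds and foliations in noncompact symmetric spaces*, arXiv:1411.1683.
- [Ko] N. Koike, *Complex hyperpolar actions with a totally geodesic orbit*, Osaka J. Math. 44 (2007).
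- [K02] A. Kollross, *A classification of hyperpolar and cohomogeneity one actions*, Trans. Amer. Math. Soc. 354 (2002).
- [K11] A. Kollross, *Duality of symmetric spaces and polar actions*, J. Lie Theory 21 (2011); arXiv:1101.1675.
- [K17] A. Kollross, *Hyperpolar actions on reducible symmetric spaces*, Transform. Groups 22 (2017); arXiv:1412.2626.
- [M55] G. D. Mostow, *Self-adjoint groups*, Ann. of Math. 62 (1955).
- [M56] G. D. Mostow, *Fully reducible subgroups of algebraic groups*, Amer. J. Math. 78 (1956).
- [OST] T. Otero, I. Solonenko, H. Tamaru, *Cohomogeneity one actions on symmetric spaces of mixed type*, arXiv:2606.19323.
- [PT] R. S. Palais, C.-L. Terng, *A general theory of canonical forms*, Trans. Amer. Math. Soc. 300 (1987).
- [SS] V. Sanmartín-López, I. Solonenko, *Classification of cohomogeneity-one actions on symmetric spaces of noncompact type*, arXiv:2501.05553.
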